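\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\ca}{\operatorname{cap}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Stallings' theorem for discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Stallings' ends theorem for discrete quantum groups, and more generally for rigid $C^*$-tensor categories. A finitely generated category has more than one end if and only if, up to Morita equivalence, it is an amalgamated free product or an HNN extension over a finite subcategory. The free product hidden in the fusion rules of the quantum reflection groups $H_n^{s+}$ is an instance of this general phenomenon.
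\end{abstract}

\maketitle

\section*{Introduction}

The irreducible representations of the free quantum groups are labeled by words, and their tensor products are computed by concatenation and cancellation. Such rules were found by Banica for $U_n^+$ and $S_n^+$ \cite{ba1}, \cite{ba2}, and by Banica and Vergnioux for the quantum reflection groups $H_n^{s+}$ \cite{bv1}. The latter paper introduces the notion of free fusion semiring, and raises the problem of understanding what freeness for a quantum group really is. For the quantum groups defined by noncrossing partitions, the fusion rules were later determined by Freslon and Weber \cite{fwe}, and those which are free were described by Freslon \cite{fre}.

Whenever the words involve at least two letters, some free product has turned out to be responsible for them. The main results in this direction are as follows:
\begin{enumerate}
\item The dual of $U_n^+$ embeds into the free product of $\mathbb Z$ with the dual of $O_n^+$, as shown in \cite{ba1}.

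\item The fusion semiring of $H_n^{s+}$ embeds into the free product of $\mathbb Z_s$ with the fusion semiring of $SU_2$, by Theorem 8.2 of \cite{bv1}. Lemeux and Tarrago lifted this to the level of categories \cite{lta}.

\item The free wreath products were related by Tarrago and Wahl \cite{twa} to the free composition of Bisch and Jones \cite{bjo}, and by Fima and Troupel \cite{ftr} to graphs of operator algebras.

\item Free products, amalgams, HNN extensions and graphs of discrete quantum groups have been studied by Wang, Vergnioux, Fima and Freslon \cite{wan}, \cite{ver}, \cite{fim}, \cite{ffr}.
\end{enumerate}

In all this work the decomposition is either assumed, or extracted from an explicit presentation. For groups much more is known. By a theorem of Stallings \cite{st1}, \cite{st2}, a finitely generated group splits over a finite subgroup exactly when its Cayley graph has more than one end. As far as we know, no quantum version of this theorem was available.

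We prove here such a version, for any finitely generated rigid $C^*$-tensor category. For a compact matrix quantum group $G$, of Kac type or not, the result is that the following conditions are equivalent:
\begin{enumerate}
\item The fusion graph of $G$, or of the modules over some finite dimensional ergodic $G$-$C^*$-algebra, has at least two ends.

\item $\Ext^1_{\mathcal O(G)}(\mathbb C,\mathcal O(G))\neq0$.

\item $\Rep(G)$ is Morita equivalent to a nontrivial amalgamated free product, or to an HNN extension, over a finite subcategory.
\end{enumerate}

Thus a coarse property of the fusion rules forces an exact decomposition of the category. The same holds for any subfactor whose principal graph has two ends or more. The Morita equivalence cannot be omitted, as $H_n^{s+}$ shows.

The general plan of the proof is the classical one, due to Bergman and Dunwoody \cite{ber}, \cite{du2}, see also \cite{kro}: a cut of minimal size does not cross its translates. The obstacle is that in a tensor category the intersection of a cut with a translate is not a set any more, but a family of projections. The heart of the paper is a rounding theorem, which replaces such a family by a genuine cut, of no larger size, in a Morita equivalent category. The idea that an extremal object for a submodular function produces an algebra is borrowed from Hamidoune's isoperimetric method and its linear versions \cite{ham}, \cite{bsz}.

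The paper is organized as follows. In 1-2 we define ends and splittings, and we state the theorem. In 3-6 we introduce the quantum cuts, and we prove the rounding theorem. In 7-8 we construct a nested cut, and then the splitting. Section 9 contains the applications, and section 10 some open questions.

\section{Ends of categories}

By a category we mean a rigid $C^*$-tensor category with simple unit, closed under finite direct sums and subobjects. See \cite{ntu}. Subcategories are full and closed under all the operations, and a category is finite if it has finitely many simple objects.

We write $xy$ for $x\otimes y$, $d$ for the intrinsic dimension, $\Tr$ for the categorical trace, and $N(z,y)=\dim\Hom(z,y)$. Subobjects are identified with projections. For $z$ simple, $z\subset y$ also means that $z$ is a summand of $y$. We use freely the Frobenius reciprocity:
$$N(z,xy)=N(y,\bar xz)=N(x,z\bar y)$$

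We fix a finitely generated category $\C$, and a generator $u\simeq\bar u$ containing $1$. The length $|t|$ of a simple object is the smallest $n$ such that $t\subset u^n$.

A Q-system will always be a connected one, i.e. a $C^*$-Frobenius algebra $Q$ with $N(1,Q)=1$. For $\C=\Rep(G)$ these are the finite dimensional ergodic $G$-$C^*$-algebras. Given two Q-systems $b,c$ in $\C$, we denote by $\B(b,c)$ the $b$-$c$-bimodules in $\C$. The trivial Q-system is denoted $a$, so that $\B(a,a)=\C$. The following facts are standard, see \cite{bkl}, \cite{chj}:
\begin{enumerate}
\item $\B$ is a rigid $C^*$-2-category. The dimension $d$ is additive, multiplicative and invariant under conjugation, and $d(x)\geq1$ for $x\neq0$.

\item For $x\in\B(b,c)$ simple, $\bar xx$ is a Q-system in $\B(c,c)$. Conversely, any Q-system $S$ in $\B(c,c)$ is of the form $\bar mm$, with $m\in\B(c',c)$ simple, and $w\to\bar mw$ identifies $\B(c',a)$ with the left $S$-modules in $\B(c,a)$.
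\end{enumerate}

The categories $\B(b,b)$ are those Morita equivalent to $\C$. See for instance \cite{nya}.

\begin{definition}
$X_b$ is the graph whose vertices are the simple objects of $\B(b,a)$, with $y,y'$ adjacent when $y'\subset yu$.
\begin{enumerate}
\item The boundary $\partial A$ of $A\subset X_b$ is the set of endpoints of the edges joining $A$ to its complement.

\item $A$ is a cut if $\partial A$ is finite. It is essential if both $A$ and its complement are infinite.

\item $\C$ has more than one end if some $X_b$ has an essential cut.
\end{enumerate}
\end{definition}

The graphs $X_b$ are connected and locally finite, and the cuts do not depend on $u$. The graph $X_a$ is the usual fusion graph, whose growth was studied in \cite{bv2}. The other graphs are needed as well. For instance for $\Rep(O_2)$ the graph $X_a$ has one end, while $b=C(O_2/SO_2)$ gives a graph with two ends.

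\section{Splittings}

We define the splittings through the normal form theorem. If $V,W$ are sets of simple objects, $VW$ denotes the set of simple summands of their products.

\begin{definition}
A splitting of a category $\D$ consists of four sets of simple objects $V_{\eta\eps}$, with $\eta,\eps\in\{+,-\}$, generating $\D$ and satisfying:
\begin{enumerate}
\item $V_{\eta\zeta}V_{\zeta\eps}\subset V_{\eta\eps}$ and $\bar V_{\eta\eps}=V_{\eps\eta}$.

\item $F=V_{++}\cap V_{--}$ is finite, contains $1$, and does not meet $V_{+-}$.

\item No reduced word contains $1$. Here a reduced word is a product $x_1\ldots x_n$ with $n\geq1$, $x_i\in V_{\eta_i\eps_i}\setminus F$ and $\eta_{i+1}=-\eps_i$.

\item Either $V_{+-}\neq\emptyset$, or both $V_{++},V_{--}$ are different from $F$.
\end{enumerate}
If $V_{+-}=\emptyset$ we call $\D$ the amalgamated free product of $V_{++},V_{--}$ over $F$. Otherwise we call $\D$ an HNN extension over $F$.
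\end{definition}

For a group, the first case is the usual amalgam. In the second case we have $V_{++}=H$, $V_{+-}=Ht$, $V_{--}=t^{-1}Ht$, and (3) is Britton's lemma.

In general $V_{+-}$ is a Morita equivalence between $V_{++}$ and $V_{--}$, which need not contain an invertible object. This happens for $U_n^+$. If $v$ is its fundamental representation, then $V_{++}$ and $V_{--}$ are generated by $v\bar v$ and $\bar vv$, the set $V_{+-}$ consists of the summands of the products $v\bar v\ldots\bar vv$, and $F=\{1\}$.

\begin{theorem}\label{main}
A finitely generated category has more than one end if and only if it is Morita equivalent to a category having a splitting.
\end{theorem}

We begin with the easy implication. The other one occupies sections 3-8.

\begin{proposition}\label{easy}
If $\B(b,b)$ has a splitting, then $X_b$ has an essential cut.
\end{proposition}

\begin{proof}
Let $A^\eta$ be the set of summands of the reduced words with $\eta_1=\eta$. If two reduced words $w,w'$ begin with opposite signs then $\bar ww'$ is reduced, so $A^+\cap A^-=\emptyset$.

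Multiply a reduced word on the right by $v\in V_{\eta\eps}$. Either the product is reduced, or $v$ can be merged with the last letter, any resulting summand in $F$ being then merged with the previous letter. This shows that $F,A^+,A^-$ cover all the simple objects. It also shows that $yv$ stays in $A^\eta$ for any $y\in A^\eta$ outside the finite set $F\bar v$. Thus right multiplication by any fixed object preserves $A^+$ and $A^-$, up to finitely many exceptions.

By (4) there is a reduced word $w$ with $\eta_1=+$ and $\eps_n=-$. Its powers are reduced, so the set $S$ of their summands lies in $A^+$, and $\bar S\subset A^-$. If $S$ were finite, then since $Sw\subset S$ we would have:
$$d(w)\sum_{y\in S}d(y)^2=\sum_{y,z\in S}d(y)d(z)N(z,yw)=\sum_{z\in S}d(z)\sum_{y\in S}d(y)N(y,z\bar w)$$

This forces $S\bar w\subset S$, hence $1\in S$, contradicting (3). So $A^+,A^-$ are infinite.

Finally, fix $0\neq m\in\B(a,b)$. If $y,y'\in X_b$ are equal or adjacent, and $z\subset ym$, $z'\subset y'm$, then $z'\subset z\bar mum$. Hence the vertices $y$ such that $ym$ meets $A^+$ form an essential cut.
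\end{proof}

\section{Quantum cuts}

Let $x\in\B(b,c)$. A family of subobjects $p_y\subset xy$, indexed by $y\in X_c$, defines a subobject $p_Y\subset xY$ for any $Y\in\B(c,a)$, by decomposing $Y$ into simple objects.

\begin{definition}
Such a family $p$ is flat outside $R\subset X_c$ if $p_{yu}=p_yu$ for all $y\notin R$. It is a quantum cut in $x$ if it is flat outside a finite set. We call it infinite if $p_y\neq0$ for infinitely many $y$, and essential if $p$ and $p^\perp$ are infinite.
\end{definition}

The quantum cuts in the unit of $\B(c,c)$ are the cuts of $X_c$. Any subobject $k\subset x$ gives a constant quantum cut, $k_y=ky$. We have the following operations:
\begin{enumerate}
\item The lattice operations $\wedge,\vee,\perp$, performed for each $y$.

\item The left translate $(zp)_y=zp_y$, which lives in $zx$.

\item The right translate $(pm)_w=p_{mw}$, which lives in $xm$.

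\item The transpose $p^t$, which lives in $\bar x$. It is obtained by transporting the subspaces $\Hom(z,p_y)\subset\Hom(z,xy)$ through the antilinear Frobenius isomorphism $\Hom(z,xy)\to\Hom(y,\bar xz)$.
\end{enumerate}

If $p,q$ are flat outside $R$, and $p_y\subset q_y$ for some $y\notin R$, then $p_{yu}\subset q_{yu}$. So the inclusion holds on the whole connected component of $y$ in $X_c\setminus R$. We refer to this as propagation.

For two subobjects $P,P'$ of the same object, we set:
$$\delta(P,P')=d(P\vee P')-d(P\wedge P')$$

This is the trace of the support of $P-P'$. So $\delta$ is a metric, invariant under $\perp$, and its nonzero values are at least $1$.

\begin{definition}
For $t\in\C$ we let $\ca_t(p)=\sum_yd(y)\delta(p_yt,p_{yt})$. The capacity of $p$, depending on a parameter $\tau\geq0$, is:
$$\ca(p)=\ca_u(p)+\tau\sum_{n\geq1}\frac{\ca_{u^n}(p)}{2^nnd(u)^{n-1}}$$
\end{definition}

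A family is a quantum cut exactly when $\ca_u$ is finite. The quantity $\ca_t$ is additive in $t$, and the triangle inequality gives $\ca_{tt'}\leq d(t')\ca_t+d(t)\ca_{t'}$. Thus:
$$\ca_u\leq\ca\leq(1+\tau)\ca_u$$

For $\tau>0$, the capacity is a combination of all the $\ca_t$ with $t$ simple, with strictly positive coefficients. Until the end of section 6, $\tau$ is arbitrary.

\begin{proposition}\label{cap}
The capacity has the following properties.
\begin{enumerate}
\item $\ca(p\wedge q)+\ca(p\vee q)\leq\ca(p)+\ca(q)$, and $\ca(p^\perp)=\ca(p)$.

\item $\ca(p\wedge k)+\ca(p\vee k)\leq\ca(p)$, for $k$ constant.

\item $\ca(zp)=d(z)\ca(p)$ and $\ca(pm)=d(m)\ca(p)$.

\item $\ca(p^t)=\ca(p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $d(P\wedge Q)+d(P\vee Q)=d(P)+d(Q)$, we have:
\begin{multline}\label{defect}
\delta(P,P')+\delta(Q,Q')-\delta(P\wedge Q,P'\wedge Q')-\delta(P\vee Q,P'\vee Q')\\
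=2d\big((P\vee P')\wedge(Q\vee Q')\big)-2d\big((P\wedge Q)\vee(P'\wedge Q')\big)\geq0
\end{multline}

(2) This follows from (1), because $\ca(k)=0$.

(3) The first formula is clear. The second one follows from the identity $\sum_wd(w)N(y,mw)=d(m)d(y)$.

(4) We have $\ca_t(p)=\sum_{y,z}d(y)d(z)\delta_{yz}$, where $\delta_{yz}$ is the dimension of the sum minus the dimension of the intersection of the subspaces $\Hom(z,p_yt)$ and $\Hom(z,p_{yt})$ of $\Hom(z,xyt)$. The antilinear Frobenius isomorphism onto $\Hom(y,\bar xz\bar t)$ maps these to $\Hom(y,p^t_{z\bar t})$ and $\Hom(y,p^t_z\bar t)$. Thus $\ca_t(p)=\ca_{\bar t}(p^t)$, and $u^n$ is self-conjugate.
\end{proof}

Observe that flatness and capacity depend only on the lattice of subobjects. They are therefore unchanged by a possibly non-unitary isomorphism $x\simeq x'$, and by passing to the quotient $x/k$, when $p$ contains the constant $k$.

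\begin{lemma}\label{scalar}
Let $x,y$ be simple. If a projection $p_y\in\End(xy)$ satisfies $(p_y\otimes1_t)(1_x\otimes g)=(1_x\otimes g)p_y$ for all $t\in\C$ and $g:y\to yt$, then $p_y\in\{0,1\}$.
\end{lemma}

\begin{proof}
Take $t=\bar yy$ and $g=r\otimes1_y$, with $r:1\to y\bar y$ the duality map, and compose with $1_x\otimes g^*$. We get $(id\otimes\Tr_y)(p_y)\otimes1_y=d(y)p_y$, and the left term is a scalar.
\end{proof}

We can now round the quantum cuts which are classical at infinity.

\begin{proposition}\label{coarea}
Let $p$ be an essential quantum cut in a simple object $x$, with $p_y\in\{0,xy\}$ for all but finitely many $y$. Then there is an essential cut $A$ with:
$$\ca(A)\leq\ca(p)/d(x)$$
If $\tau>0$, and $p_y\notin\{0,xy\}$ for some $y$, the inequality can be made strict.
\end{proposition}

\begin{proof}
Let $f(y)=d(p_y)/d(xy)$, so that $(\Tr_x\otimes id)(p_y)=d(x)f(y)$. Fix $y,t$, let $E_{y'}$ be the isotypic projections of $yt$, acting on $xyt$, and set:
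$$\Delta=p_y\otimes1_t-p_{yt},\qquad W=\sum_{y'}{\rm sgn}(f(y)-f(y'))E_{y'}$$

These are contractions. With $\Pi$ the support of $\Delta$, we have:
$$d(x)\sum_{y'}N(y',yt)d(y')|f(y)-f(y')|=\Tr(\Delta W)\leq\|\Delta\|_2\|\Pi W\|_2\leq\Tr(\Pi)$$

Here $\Tr(\Pi)=\delta(p_yt,p_{yt})$. By summing over $y,t$ we obtain:
$$d(x)\int_0^1\ca(\{f>\theta\})\,d\theta\leq\ca(p)$$

The sets $\{f>\theta\}$, with $0<\theta<1$, are essential cuts, so the first assertion follows.

If $\tau>0$ and the last inequality is an equality, then equality holds for all $y,t$. Since $W^2\leq1-E_y$, this gives $\Pi E_y=0$, so $\Delta E_y=0$. Then Lemma \ref{scalar} applies, and $p_y\in\{0,xy\}$ for all $y$.
\end{proof}

\section{Subalgebras}

New Q-systems will be produced by the following known fact, see \cite{liu}.

\begin{lemma}\label{subalg}
If $x$ is simple, any unital subalgebra $S$ of $Q=\bar xx$ is self-conjugate, and is a Q-system.
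\end{lemma}

\begin{proof}
The multiplication $\nu:SQ\to Q$ is of the form $\nu_0\otimes1_x$, with $\nu_0:S\bar x\to\bar x$. Since $\bar x$ is simple, $\nu_0\nu_0^*$ and $(\Tr_S\otimes id)(\nu_0^*\nu_0)$ are the same scalar $\gamma>0$. Hence the map
$$\Theta(T)=\gamma^{-1}\nu(1_S\otimes T)\nu^*$$
on $\End(Q)$ is positive, unital and trace preserving. If $P$ is the projection onto $S$, we have $\Theta(P)\leq P$, so $\Theta(P)=P$, and so $\Theta(1-P)=1-P$.

Thus $S^\perp$ is a left $S$-submodule of $Q$. In particular the duality pairing $QQ\to1$ vanishes on $SS^\perp$, which means that $P$ is equal to its conjugate. So $S$ is a $*$-subalgebra of $Q$, i.e. an intermediate Q-system.
\end{proof}

As a first application, quantum cuts become constant on a given component, after a change of Q-system. For $\Omega\subset X_c$ and $v\in\B(c,c)$, call flat function on $\Omega$ a family $\lambda_y:vy\to y$, indexed by $y\in\Omega$, such that
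$$(\lambda_y\otimes1_u)(1_v\otimes g)=g\lambda_{y'}$$
for all $y,y'\in\Omega$ and all $g:y'\to yu$.

\begin{lemma}\label{branch}
Let $\Omega$ be a component of $X_c\setminus R$. There are a Q-system $D=\bar mm$, with $m\in\B(c',c)$, and vertices $w_y\in X_{c'}$ with $\bar mw_y=y$ for $y\in\Omega$, having the following property. For any quantum cut $p$ in any $x$, flat outside $R$, there is a subobject $k\subset x\bar m$ such that $p_y=kw_y$ for all $y\in\Omega$.
\end{lemma}

\begin{proof}
Fix $y_1\in\Omega$. Since $\Omega$ is connected, a flat function is determined by $\lambda_{y_1}$, which amounts to a morphism $v\to y_1\bar y_1$. Let $D\subset y_1\bar y_1$ be the sum of the images of all these morphisms. Then $D$ carries a flat function $\lambda^D$, through which all the others factor.

Flat functions can be composed, so $D$ is a unital subalgebra, and by Lemma \ref{subalg} we have $D=\bar mm$. The maps $\lambda^D_y$ define a $D$-module structure at $y=y_1$, hence at any $y\in\Omega$. This gives the objects $w_y$.

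The projections $p_y$, viewed as maps $\bar xxy\to y$, form a flat function. Hence $p_y=(1_x\otimes\lambda_y^D)(\varphi\otimes1_y)$, for a certain $\varphi:x\to x\bar mm$. This reads $p_y=\varphi'\otimes1_{w_y}$, where $\varphi'\in\End(x\bar m)$ corresponds to $\varphi$, and we let $k$ be the image of $\varphi'$.
\end{proof}

\section{A minimization problem}

We prove here that a certain minimum is multiplicative under left translation. The argument is the one giving the invariance of a Harder-Narasimhan filtration: the largest minimizer is unique. In order to have enough symmetries, we use the following result \cite{pop}, \cite{bhp}. There is a ${\rm II}_1$ factor $M$ such that $\C$ is equivalent to a full subcategory of the $M$-$M$-bimodules, with the left and right von Neumann dimensions both equal to $d$.

Fix a finite set $R\subset X_c$, a set $\Omega_0\subset X_c$, a vertex $y_1$, and $\sigma\geq0$. Let $e\subset\bar y_1y_1$ be the copy of the unit. For $0\neq z\in\B(b,a)$, denote by $L(z)$ the set of pairs $(p,k)$, with $p$ a quantum cut in $z\bar y_1$ flat outside $R$, and $k\subset z\bar y_1$ a subobject, such that:
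$$ze\subset p_{y_1},\qquad p_y\subset ky\quad\text{for }y\in\Omega_0$$

\begin{proposition}\label{tensor}
The function $J(p,k)=\ca(p)+\sigma d(k)$ has a minimum $J_0$ on $L(1)$, and we have $J\geq d(z)J_0$ on $L(z)$.
\end{proposition}

\begin{proof}
After a left translation by an object of $\B(a,b)$ we may assume $z\in\C$. Then each $z\bar y_1y$ is an $M$-$M$-bimodule.

{\bf Step 1.} We enlarge the problem. Let $\widetilde L$ be the set of pairs $(p,k)$ of families of closed right $M$-submodules $p_y,k_y\subset z\bar y_1y$, with $p$ flat outside $R$, $k$ flat everywhere, $ze\subset p_{y_1}$, and $p_y\subset k_y$ on $\Omega_0$. We define $J$ on $\widetilde L$ by using the right von Neumann dimension, with $d(k)=\dim(k_{y_1})/d(y_1)$. This extends the function on $L(z)$.

Tensoring by $u$ is a normal $*$-homomorphism on right module maps, so $\widetilde L$ is stable under arbitrary meets and joins. By \eqref{defect}, $J$ is submodular.

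Moreover, $J$ is continuous along monotone nets. Indeed, such nets converge for $\delta$ at each $y$, and $\ca_{u^n}$ involves only the vertices within distance $n$ from $R$. The series defining $\ca$ converges uniformly, because $\ca_u$ is bounded on $\widetilde L$.

{\bf Step 2.} By submodularity, $J-\inf J$ is subadditive under joins. If its value at $\xi_n$ is at most $2^{-n}$, then $\bigwedge_n\bigvee_{i\geq n}\xi_i$ is a minimizer. For the same reason, the join $(p,k)$ of all the minimizers is a minimizer.

{\bf Step 3.} The unitaries of the right module $z$ act on $\widetilde L$, and preserve $J$ and the order. So they fix $(p,k)$. The right module maps of $z\otimes_MY$ which commute with these unitaries are of the form $1\otimes T$, with $T$ a bimodule map of $Y$. By fullness we get $p=zp'$ and $k=zk'$, with $p',k'$ quantum cuts in $\bar y_1$.

Since $k'$ is flat everywhere, it is constant, by Lemma \ref{scalar} and propagation. Thus $(p',k')\in L(1)$, and the minimum of $J$ on $\widetilde L$ is $d(z)J(p',k')$. The case $z=1$ gives the first assertion, and the general case gives the second one.
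\end{proof}

\section{The rounding theorem}

Let $R\subset X_c$ be finite. By adding to $R$ the finite components of its complement, we may assume that the components $\Omega_0,\ldots,\Omega_r$ of $X_c\setminus R$ are all infinite.

If $q$ is a quantum cut in $x$, flat outside $R$, its span $\spn(q)$ is the smallest $k\subset x$ such that $q_y\subset ky$ for all $y\notin R$. By propagation, it is the same to ask this for all but finitely many $y$.

\begin{proposition}\label{source}
Let $\mathcal Q$ be the class of quantum cuts, in all the objects of all the $\B(b,c)$, which are flat outside $R$ and vanish on $\Omega_0$. If $\mathcal Q$ has an infinite member, there is an essential cut $A$, in some $X_{c'}$, such that for all $q\in\mathcal Q$:
$$\ca(q)\geq\ca(A)\,d(\spn(q))$$
\end{proposition}

\begin{proof}
For $i\geq1$ choose $y_i\in\Omega_i$. Let $\sigma_i\in[0,\infty]$ be the infimum of $\ca(q)/d(y_i)$, over the $q\in\mathcal Q$ in $\bar y_i$ such that $q_{y_i}$ contains the unit. If $\sigma_i$ is finite it is attained, by Proposition \ref{tensor} with any $\sigma>\sigma_i$, since a minimizer must then have $k=0$.

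{\bf Step 1.} We claim that for any real number $0\leq\sigma\leq\min\sigma_i$ we have:
\begin{equation}\label{span}
\ca(q)\geq\sigma\,d(\spn(q))\qquad\text{for all }q\in\mathcal Q
\end{equation}

We argue by induction on the number of components on which $q$ is nonzero. Let $q$ live in $x$, and assume $z=q_{y_i}\neq0$. The inclusion $z\subset xy_i$ corresponds to a map $\varphi:z\bar y_i\to x$, whose image $k$ is the smallest subobject with $z\subset ky_i$.

The quantum cut $(q\vee k)/k$ belongs to $\mathcal Q$, vanishes on $\Omega_i$, and has span $\spn(q)/k$. So by induction and Proposition \ref{cap} (2), it is enough to prove $\ca(q\wedge k)\geq\sigma d(k)$.

The preimage $\varphi^{-1}(q)$ has the same capacity as $q\wedge k$, and $(\varphi^{-1}(q),\ker\varphi)$ belongs to the set $L(z)$ associated to $y_i$. Since $\bar y_i$ is simple and $\sigma\leq\sigma_i$, we have $J_0\geq\sigma d(y_i)$. So Proposition \ref{tensor} gives, as required:
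$$\ca(q\wedge k)\geq\sigma d(z)d(y_i)-\sigma d(\ker\varphi)=\sigma d(k)$$

Since $\mathcal Q$ has an infinite member, $\min\sigma_i$ is finite. We take from now on $\sigma=\min\sigma_i$, and it remains to find an essential cut with $\ca(A)\leq\sigma$.

{\bf Step 2.} Choose an infinite $q\in\mathcal Q$, in a simple object $x$, with $\ca(q)=\sigma d(x)$. Let $p=q^\perp$, and let $\Omega$ be the union of the components on which $q\neq0$. With $e\subset\bar xx$ the unit, let $S\subset\bar xx$ be the largest subobject such that:
$$Sy\subset\bar xp_y\vee ey\qquad\text{for all }y\notin R$$

Then $S$ is also the largest subobject with $Sy\subset(\bar xp\vee S)_y$ for all $y\notin R$. Thus $(\bar xp\vee S)^\perp$, which belongs to $\mathcal Q$, has span $S^\perp$. By \eqref{span} and Proposition \ref{cap}:
\begin{equation}\label{small}
\ca(\bar xp\wedge S)\leq\sigma d(x)^2-\sigma d(S^\perp)=\sigma d(S)
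\end{equation}

{\bf Step 3.} We claim that $S$ is a subalgebra. The condition defining $S$ is empty for $y\notin\Omega$. For $y\in\Omega$, let $\pi_y:xy\to q_y$ be the projection, whose kernel is $p_y$. The corresponding map $y\to\bar xq_y$ is nonzero, hence injective, and its image is that of $ey$ under $1_{\bar x}\otimes\pi_y$. So the condition says that there is a map $\lambda_y:Sy\to y$, necessarily unique, such that
$$\pi_y(\rho\otimes1_y)=\pi_y(1_x\otimes\lambda_y)$$
where $\rho:xS\to x$ is the restriction of the right action of $\bar xx$. By using this twice:
$$\pi_y\big(\rho(\rho\otimes1_S)\otimes1_y\big)=\pi_y\big(1_x\otimes\lambda_y(1_S\otimes\lambda_y)\big)$$

Hence the image of the multiplication $SS\to\bar xx$ satisfies the same condition, and so lies in $S$. By uniqueness, $\lambda_y$ is an action of $S$ on $y$. Observe also that for $y\in\Omega$, the kernel of $\lambda_y$ is $(\bar xp\wedge S)_y$.

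{\bf Step 4.} By Lemma \ref{subalg} we have $S=\bar mm$, with $m\in\B(c',c)$. For $y\in\Omega$ the module $(y,\lambda_y)$ is a vertex $w_y\in X_{c'}$, with $\bar mw_y=y$. Let $A_0$ be the set of these vertices.

Since $N(w_y,my')=\delta_{yy'}$, the object $my$ has exactly one summand in $A_0$ if $y\in\Omega$, and none otherwise. As $\Omega$ and $\Omega_0$ are infinite, so are $A_0$ and its complement.

Each $(\bar xp\wedge S)_y$ is a left $S$-submodule of $Sy$, so we have $\bar xp\wedge S=\bar mp'$, for a quantum cut $p'$ in $m$. By \eqref{small}, $\ca(p')\leq\sigma d(m)$. For $y\in\Omega$, the subobject $p'_y$ is the kernel of $my\to w_y$, and for the other $y\notin R$ it is all of $my$. Thus for any $y\notin R$, it is the sum of the summands of $my$ which are not in $A_0$.

This means that, with finitely many exceptions, the transpose of $p'$ is $0$ at $w\in A_0$, and is $\bar mw$ at $w\notin A_0$. By Propositions \ref{cap} (4) and \ref{coarea}, there is an essential cut with $\ca(A)\leq\sigma$.
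\end{proof}

We now remove the vanishing assumption.

\begin{theorem}\label{round}
Let $R\subset X_c$ be finite, and consider the essential quantum cuts $p$, in simple objects $x$, which are flat outside $R$. If there are any, then there is an essential cut $A$, in some $X_b$, such that for all of them:
$$\ca(A)\leq\ca(p)/d(x)$$
\end{theorem}

\begin{proof}
Apply Lemma \ref{branch} to an infinite component $\Omega$ of $X_c\setminus R$. The translates $p'=p\bar m$ are flat outside a finite set $R'\subset X_{c'}$, independent of $p$, and we may assume that all the components of its complement are infinite. Let $\Omega_0$ be a component containing some $w_y$, and let $\mathcal Q$ be the corresponding class.

Given $p$, there is $k\subset x\bar m$ with $p'_{w_y}=kw_y$. By propagation, the quantum cuts $(p'\vee k)/k$ in $x\bar m/k$, and $k\ominus(p'\wedge k)$ in $k$, belong to $\mathcal Q$.

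We claim that both have full span. It is enough to check that neither $p'$ nor $p'^\perp$ contains a nonzero constant $l$ outside a finite set. If $lw\subset p_{\bar mw}$ for almost all $w$, then $lmy\subset p_{\bar mmy}$ for almost all $y$. By applying the duality map $\bar mm\to1$, we see that $p$ contains almost everywhere the image of the map $lm\to x$. This image is $x$, by simplicity, so $p$ is not essential. The same applies to $p^\perp$.

With $A$ given by Proposition \ref{source}, we conclude that:
$$d(m)\ca(p)=\ca(p')\geq\ca(p'\vee k)+\ca(p'\wedge k)\geq\ca(A)\,d(x)d(m)$$

This gives the result.
\end{proof}

\section{Minimal cuts}

We assume from now on that $\C$ has more than one end. Let $\kappa_\tau$ be the infimum of the capacities of the essential cuts, in all the graphs $X_b$. By Theorem \ref{round}, for any essential quantum cut $p$ in a simple object $x$ we have:
\begin{equation}\label{lower}
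\ca(p)\geq\kappa_\tau d(x)
\end{equation}

We first prove that the infimum is attained. The following lemma plays the role of the finiteness of the tight cuts of given size, in Thomassen and Woess \cite{two}. We denote by $B_r\subset X_a$ the set of objects of length at most $r$.

\begin{lemma}\label{local}
There are $\epsilon>0$ and $\ell\in\mathbb N$ such that for any essential cut $A\subset X_b$ with $\ca_u(A)<\kappa_0+\epsilon$, and any $y\in\partial A$, the quantum cut $Ay$ is flat outside $B_\ell$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Fix $r$. For $n>r$ and $v\in\C$, consider the families $\lambda_t:vt\to t$, indexed by $t\in B_{n+1}$, such that $\lambda_{tu}=\lambda_t\otimes1_u$ for $r<|t|\leq n$. Such a family is determined by its restriction to $B_{r+1}$.

These restrictions form a finite dimensional space, which decreases with $n$, and which is zero for all but finitely many simple $v$. So the spaces are stationary from some $n=g(r)$ on, for all $v$ at once. We take $g(r)>r$ large enough for $B_{g(r)-1}$ to contain the finite components of $X_a\setminus B_r$.

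Let $p$ be a quantum cut in $x\in\B(b,a)$, with $p_{tu}=p_tu$ for $r<|t|\leq g(r)$. The above, with $v=\bar xx$, gives a family $p'$, flat outside $B_r$, which agrees with $p$ on $B_{g(r)+1}$. It consists of projections, because for $|t|>r$ the neighbors of $t$ carry direct summands of $p'_t\otimes1_u$.

{\bf Step 2.} Let $K=\kappa_0+1$ and $\epsilon=1/K$. Given $A,y$ as in the statement we have $d(y)\leq\ca_u(A)<K$, so the essential quantum cut $p=Ay$ satisfies:
$$\ca_u(p)<\kappa_0d(y)+1,\qquad\ca_u(p)<K^2$$

Let $T$ be the set of $t$ with $p_{tu}\neq p_tu$. It contains $1$. Each of its elements contributes at least $1$ to $\ca_u(p)$, so it has fewer than $K^2$ elements.

Set $r_0=0$, $r_{j+1}=g(r_j)$, and $\ell=r_{\lceil K^2\rceil}$. Then for some $r=r_j\leq\ell$, the set $T$ does not meet $B_{g(r)}\setminus B_r$. We claim that $T\subset B_r$.

If not, the quantum cut $p'$ from Step 1 satisfies $\ca_u(p')\leq\ca_u(p)-1$, so by \eqref{lower} it is not essential. After replacing $A$ by its complement if needed, $p'$ vanishes on the infinite components of $X_a\setminus B_r$. So $p$ vanishes at lengths $g(r)$ and $g(r)+1$. Replacing $p$ by $0$ on $B_{g(r)}$ then gives an essential quantum cut of capacity at most $\ca_u(p)-1$, contradicting \eqref{lower}.
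\end{proof}

\begin{proposition}\label{attained}
For $\tau>0$ small, there is an essential cut of capacity $\kappa_\tau$.
\end{proposition}

\begin{proof}
Choose $\tau$ with $\tau\kappa_0<\epsilon$, so that $\kappa_\tau<\kappa_0+\epsilon$. Lemma \ref{local} applies to the essential cuts $A$ of capacity close enough to $\kappa_\tau$, and $\ca(Ay)/d(y)=\ca(A)$. So Theorem \ref{round}, with $c=a$ and $R=B_\ell$, gives the result.
\end{proof}

We fix such a $\tau$, and a minimal cut $A\subset X_b$. We write $\kappa=\kappa_\tau$, $\D=\B(b,b)$, $A^+=A$ and $A^-=X_b\setminus A$.

For groups, the next result comes from the edges joining opposite corners of two crossing cuts. Here the corners could be in generic position, and we use a dimension count instead.

\begin{theorem}\label{nested}
For any simple $x\in\D$ there are signs $\eta,\eps$ such that all the summands of $xy$, for all $y\in A^\eps$, belong to $A^\eta$.
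\end{theorem}

\begin{proof}
Consider the four corners $q^{\eps,\eta}=xA^\eps\wedge A^\eta x$. Thus $q_y^{\eps,\eta}$ is the part of $xy$ lying in $A^\eta$ if $y\in A^\eps$, and is $0$ otherwise. We have to prove that one corner is zero, and we assume the contrary.

Let $\alpha^\eta(y)$ be the proportion of the dimension of $xy$ which lies in $A^\eta$, and let $\beta^\eps(z)$ be the proportion of the dimension of $\bar xz$ which lies in $A^\eps$.

{\bf Step 1.} Assume that $q^{\eps,\eta}$ and $q^{-\eps,-\eta}$ are infinite. We claim that $q^{\eps,\eta}$ has capacity $\kappa d(x)$, and that for $y\in A^\eps$ and $z\in A^\eta$ we have
\begin{equation}\label{count}
\alpha^{-\eta}(y)+\beta^{-\eps}(z)\leq1
\end{equation}
with strict inequality if $z\subset xy$.

Indeed, $xA^\eps$ and $A^\eta x$ have capacity $\kappa d(x)$. Their meet $q^{\eps,\eta}$ and their join $(q^{-\eps,-\eta})^\perp$ are essential. By \eqref{lower} both have capacity $\kappa d(x)$, and we have equality in Proposition \ref{cap} (1). Since $\tau>0$, the defect \eqref{defect} vanishes for all $y$ and all simple $t\in\C$.

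Now the subobject $q_y^{\eps,-\eta}t\wedge q_{yt}^{-\eps,\eta}$ is contained in the first subobject on the right of \eqref{defect}, and is orthogonal to the second one. So it is zero.

Let $Y$ be the part of $xy$ lying in $A^{-\eta}$, and $Y_t$ the part of $yt$ lying in $A^{-\eps}$. By taking morphisms from $z$ into $xyt$, we get:
$$N(z,Yt)+N(z,xY_t)\leq N(z,xyt)$$

For $t=1$ the left side is zero, so the inequality is strict there if $z\subset xy$. We multiply by $d(t)$ and sum over $t$. By Frobenius reciprocity, the three terms give $d(x)d(y)d(z)$ times $\alpha^{-\eta}(y)$, $\beta^{-\eps}(z)$ and $1$. This proves the claim.

{\bf Step 2.} Assume that the four corners are infinite. Choose $y_\pm,z_\pm\in A^\pm$, with $z_+$ or $z_-$ a summand of $xy_+$. We add the four inequalities \eqref{count} for the pairs $(y_\eps,z_\eta)$. Since $\alpha^++\alpha^-=\beta^++\beta^-=1$ we obtain $4<4$, a contradiction.

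{\bf Step 3.} Assume that some corner, say $q^{\eps,-\eta}$, is not infinite. Then $q^{\eps,\eta}$ and $q^{-\eps,-\eta}$ agree almost everywhere with $xA^\eps$ and $A^{-\eta}x$, so Step 1 applies. By the second assertion in Proposition \ref{coarea}, $q^{\eps,\eta}_y\in\{0,xy\}$ for all $y$.

Since $q^{\eps,-\eta}\neq0$, there is $y\in A^\eps$ with $\alpha^{-\eta}(y)=1$. By \eqref{count} we get $\beta^{-\eps}(z)=0$ for all $z\in A^\eta$. So $q^{-\eps,\eta}=0$, again a contradiction.
\end{proof}

\section{The main result}

We construct now a splitting of $\D$, by adapting the bipolar structures of Stallings \cite{st2}. Let $P_{\eta\eps}$ be the set of simple $x\in\D$ satisfying the conclusion of Theorem \ref{nested} with signs $\eta,\eps$. These four sets cover all the simple objects, and we have:
$$P_{\eta\zeta}P_{\zeta\eps}\subset P_{\eta\eps},\qquad\bar P_{\eta\eps}=P_{-\eps,-\eta}$$

Clearly $P_{\eta\eps}$ does not meet $P_{-\eta,\eps}$, and by conjugation it does not meet $P_{\eta,-\eps}$ either. Let $E$ be the union of the sets $P_{\eta\eps}\cap P_{-\eta,-\eps}$. A simple object outside $E$ belongs to exactly one $P_{\eta\eps}$, which we call its type.

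A product $x_1\ldots x_n$ will be called aligned if $x_i\in P_{\eps_{i-1}\eps_i}$, for certain signs $\eps_0,\ldots,\eps_n$.

\begin{lemma}\label{edge}
We have the following results.
\begin{enumerate}
\item $E$ is the set of simple objects of a finite subcategory.

\item If an aligned product has a summand in $E$, all its factors are in $E$.

\item For $x\notin E$, the aligned products with factors outside $E$ which contain $x$ have bounded length.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Stability under products and conjugates is clear. Fix adjacent vertices $y\in A^+$, $y'\in A^-$. For $x\in E$, any summand of $xy'$ is adjacent to a summand of $xy$, which lies on the other side. So $x$ is a summand of $z\bar y'$, for some $z\in\partial A$.

(2) It is enough to consider $h\subset x_1x_2$ with $h\in E$. Then $\bar h\in P_{\eps_2\eps_0}$, and $\bar x_1\subset x_2\bar h$ gives $\bar x_1\in P_{\eps_1\eps_0}$. So $x_1\in E$, and similarly $x_2\in E$.

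(3) Let $x$ be of type $P_{\eta\eps}$. Fix $y\in A^\eps$, a summand $z\subset xy$, a vertex $y'\in A^{-\eta}$, and a path $Z$ from $z$ to $y'$. Given $x\subset x_1\ldots x_n$ as in the statement, we have $\eps_0=\eta$, $\eps_n=\eps$, and we can choose simple objects $g_i\subset g_{i-1}x_i$, with $g_0=1$, $g_n=x$.

Since $z\subset g_ix_{i+1}\ldots x_ny$, the object $\bar g_iz$ has a summand in $A^{\eps_i}$. On the other hand, all the summands of $\bar g_iy'$ lie in $A^{-\eps_i}$. The path $Z$ lifts to a path of summands of its translates by $\bar g_i$, starting at any given summand of $\bar g_iz$. So some lift meets $\partial A$. Thus $g_i$ belongs to the finite set $Z\,\overline{\partial A}$.

It remains to check that the pairs $(g_i,\eps_i)$ are distinct. If $g_i=g_j=g$ and $\eps_i=\eps_j=\zeta$ with $i<j$, then $g\subset gh$ for a summand $h$ of $x_{i+1}\ldots x_j$. We have $h\subset\bar gg$ and $h\in P_{\zeta\zeta}$, and $h\notin E$ by (2). But the part of $\bar gg$ lying in $P_{\zeta\zeta}$ is a unital subalgebra, so is self-conjugate by Lemma \ref{subalg}. Hence $\bar h\in P_{\zeta\zeta}$, and so $h\in E$, a contradiction.
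\end{proof}

Call $x\notin E$ indecomposable if it is not a summand of an aligned product of two objects outside $E$. By Lemma \ref{edge} (3), $E$ and the indecomposable objects generate $\D$. We set:
$$V_{\eta\eps}=(E\cap P_{\eta\eps})\cup\{x\in P_{\eta,-\eps}\mid x\text{ indecomposable}\}$$

\begin{lemma}\label{vertex}
We have $\bar V_{\eta\eps}=V_{\eps\eta}$ and $V_{\eta\zeta}V_{\zeta\eps}\subset V_{\eta\eps}$.
\end{lemma}

\begin{proof}
The first formula is clear. Let $z\subset xy$, with $x\in V_{\eta\zeta}$, $y\in V_{\zeta\eps}$.

If $x,y\in E$ there is nothing to prove. If only $x\in E$, then $z\in P_{\eta,-\eps}\setminus E$, and a decomposition of $z$ would give one of $y\subset\bar xz$. The case where only $y\in E$ is symmetric.

So let $x\in P_{\eta,-\zeta}$ and $y\in P_{\zeta,-\eps}$ be indecomposable. Then $\bar x\in P_{\zeta,-\eta}$ and $\bar y\in P_{\eps,-\zeta}$. Choose signs with $z\in P_{\alpha\beta}$.

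If $\alpha=-\eta$, the product $\bar xz$ is aligned and contains $y$. Hence $\beta=-\eps$ and $z\in E$, so $z\in V_{\eta\eps}$. If $\beta=\eps$, the product $z\bar y$ is aligned and contains $x$. Hence $\alpha=\eta$ and $z\in E$, with the same conclusion.

In the remaining case $z\in P_{\eta,-\eps}\setminus E$, and we must show that $z$ is indecomposable. Assume $z\subset z_1z_2$, with $z_1\in P_{\eta\theta}\setminus E$ and $z_2\in P_{\theta,-\eps}\setminus E$. Then $\bar z_1x$ and $z_2\bar y$ have a common simple summand $h$, and we have:
$$x\subset z_1h,\qquad y\subset\bar hz_2$$

If $h\in P_{\theta\gamma}$, the first product is aligned, so $\gamma=-\zeta$ and $h\in E$. If $h\in P_{-\theta,\gamma}$, the second product is aligned, so again $\gamma=-\zeta$ and $h\in E$. In both cases $h\in E$, so both cases occur, with opposite values of $\gamma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
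In view of Proposition \ref{easy}, it remains to find a splitting of $\D$. Let $F=E\cap P_{++}$. We have $F=V_{++}\cap V_{--}$, and $F$ does not meet $V_{+-}$.

Assume first $E=F$. A reduced word is then an aligned product of objects outside $E$, so it does not contain $1$, by Lemma \ref{edge} (2). If we had $V_{+-}=\emptyset$ and $V_{--}=F$, then all the simple objects outside $F$ would be in $P_{+-}$. For $y\in A^-$ this would give $A^-\subset Fy$, which is impossible since $A^-$ is infinite. The case $V_{+-}=\emptyset$, $V_{++}=F$ is excluded in the same way. So the sets $V_{\eta\eps}$ form a splitting.

Assume now that there is $g\in E\setminus F$. We have $g\in V_{+-}$, so $V_{+-}\subset V_{++}g$ and $V_{--}\subset\bar gV_{++}g$. Thus $V_{++}$ and $E$ generate $\D$. Their intersection is $F$, and $V_{++}\neq F$ because $\D$ is infinite. Since $V_{++}\setminus F\subset P_{+-}\setminus E$ and $E\setminus F\subset P_{-+}$, the alternating products are aligned, and none of them contains $1$. So $\D$ is the amalgamated free product of $V_{++}$ and $E$ over $F$.
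\end{proof}

\section{Applications}

We begin with two situations where the ends can be seen directly.

\begin{corollary}
The following categories are Morita equivalent to categories having a splitting:
\begin{enumerate}
\item The category of $M_0$-$M_0$-bimodules generated by a finite index subfactor $M_0\subset M_1$ whose principal graph has at least two ends.

\item Any category whose fusion semiring is free in the sense of \cite{bv1}, on a finite alphabet having at least two letters.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) take $u=L^2(M_1)$. The graph $X_a$ consists of the even vertices of the principal graph, joined at distance $2$, so it has the same ends. In (2), right multiplication by a letter does not change the first letter of a word of length at least $2$. So the words beginning with a given letter form an essential cut.
\end{proof}

As an illustration, consider $H_n^{s+}$ with $n\geq4$ and $2\leq s<\infty$. By \cite{lta} its representation category is generated by the objects $vgv$, with $g\in\mathbb Z_s$, inside the free product of $\mathbb Z_s$ with a Temperley-Lieb category having generator $v$ of dimension $\sqrt n$. The bimodules over the Q-system $vv$ form the free product of $\mathbb Z_s$ with $\Rep(S_n^+)$, and this is a splitting as in Theorem \ref{main}.

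On the other hand, $\Rep(H_n^{s+})$ itself has no splitting. Indeed, by the fusion rules in \cite{bv1} it has no nontrivial finite subcategory, and no product of two nontrivial irreducible representations is irreducible. But in a splitting with $F=\{1\}$, a reduced word $x_1x_2$ is simple, because $\bar x_1x_1$ and $x_2\bar x_2$ have only the unit in common.

We turn now to the cohomological form of the theorem. The algebra $\mathcal O(G)$ acts on $\mathbb C$ by the counit.

\begin{theorem}
For a compact matrix quantum group $G$, the following are equivalent:
\begin{enumerate}
\item $\Rep(G)$ has more than one end.

\item $\Ext^1_{\mathcal O(G)}(\mathbb C,\mathcal O(G))\neq0$.

\item $\Rep(G)$ is Morita equivalent to a category having a splitting.
\end{enumerate}
These conditions hold if $\mathcal O(G)$ has global dimension $1$.
\end{theorem}

\begin{proof}
For $G$ finite all three conditions fail, so let $G$ be infinite. By Theorem \ref{main}, we only have to compare (1) and (2).

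The dual $\mathcal O(G)^*=\prod_tB(H_t)$ is an injective module under right translation, whose invariant vectors are the scalars. Its submodule $\bigoplus_tB(H_t)$ is free of rank one, generated by the Haar state. By the long exact sequence, (2) holds if and only if there is a family $f_t\in B(H_t)$ with $f_{tu}=f_t\otimes1$ for almost all $t$, which is not equal almost everywhere to a fixed scalar.

If $X_a$ has an essential cut, its characteristic function is such a family. So assume that $X_a$ has one end, and let $\Omega$ be the infinite component of the complement of a finite set. The families $(f_t)_{t\in\Omega}$ compatible with the edges of $\Omega$ are defined by equivariant linear conditions, so they form a subrepresentation of $y_1\bar y_1$, for $y_1\in\Omega$. This is the algebra $D$ of Lemma \ref{branch}. Thus (2) holds if and only if $D\neq1$ for some $\Omega$.

If $D\neq1$, consider the set of vertices $w_y$. It is a cut, because $w_yu$ is a sum of objects $w_{y'}$ as soon as the neighbors of $y$ are in $\Omega$. It is essential, because $my$ is strictly larger than $w_y$, which is its only summand in this set.

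If $D=1$ for all $\Omega$, then by Lemma \ref{branch} no quantum cut in a simple object of $\B(b,a)$ is essential. By applying this to the translates $Ay$, we see that no $X_b$ has an essential cut.

Finally, in global dimension $1$ the augmentation ideal is a finitely generated projective module, and is not a direct summand of $\mathcal O(G)$. This gives (2).
\end{proof}

Recall from \cite{mey} that the dual of $G$ is torsion free if any finite dimensional ergodic $G$-$C^*$-algebra is of the form $B(H_x)$. In this case no Morita equivalence is needed.

\begin{corollary}
Assume that the dual of a compact matrix quantum group $G$ is torsion free, and that its fusion graph has at least two ends. Then either $\mathcal O(G)$ is the free product of two nontrivial Hopf $*$-subalgebras, or $\Rep(G)$ is an HNN extension over $F=\{1\}$.
\end{corollary}

\begin{proof}
All the categories $\B(b,b)$ are equivalent to $\Rep(G)$, which therefore has a splitting. The coefficients of $F$ span a finite dimensional ergodic $G$-$C^*$-algebra having a character, so $F=\{1\}$. If $V_{+-}=\emptyset$, it follows by induction on the length that the reduced words are irreducible and distinct. By the Peter-Weyl theorem, $\mathcal O(G)$ is the free product of the algebras of coefficients of $V_{++}$ and $V_{--}$.
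\end{proof}

\section{Concluding remarks}

For groups, the theorem of Stallings is completed by Dunwoody's accessibility theorem \cite{du3}, and by the description of the groups of cohomological dimension one \cite{du1}. We have produced one splitting, and we have not proved that the process of splitting again must stop.

\begin{conjecture}
If $\mathcal O(G)$ is finitely presented, then $\Rep(G)$ is obtained from finitely many categories with at most one end, by Morita equivalences, amalgamated free products and HNN extensions over finite subcategories.
\end{conjecture}

When the finite subcategories have bounded global dimension, the $L^2$-Betti numbers studied in \cite{krv} should be the natural tool for bounding the number of steps.

The examples in \cite{bv1} suggest what the pieces should be for the free quantum groups. Unlike a free group, $S_n^+$ has a fusion graph which is a half-line, so Temperley-Lieb categories have to be allowed along with the finite ones.

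\begin{conjecture}
If all the graphs $X_b$ are quasi-isometric to trees, then $\C$ is obtained in the above way from finite categories, and from categories containing a Temperley-Lieb category, or its even part, with finite index.
\end{conjecture}

This would give an intrinsic meaning, with no reference to partitions, to the notion of freeness discussed in the last section of \cite{bv1}.

\end{document}
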